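\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\Abs}[1]{\left\Vert#1\right\Vert}
\newcommand{\gold}[1]{\mathfrak{B}(#1)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
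\numberwithin{equation}{section}

\begin{document}

\title{Dehn Fillings That Are Projectively Rigid in Every Finite Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for all but finitely many Dehn surgeries on a hyperbolic two-bridge knot, every finite cover is infinitesimally projectively rigid. In particular, these surgeries contain no immersed closed totally geodesic surface. The same holds for every one-cusped hyperbolic 3-manifold whose canonical curve contains infinitely many $\SU(2)$ characters.
\end{abstract}

\section{Introduction}

Let $N$ be a closed orientable hyperbolic 3-manifold. By Mostow rigidity its hyperbolic structure cannot be deformed. The Klein model also makes $N$ a properly convex projective manifold, and so determines a point $N_{hyp}$ in the space $\gold{N}$ of marked properly convex structures on $N$. This point need not be isolated. We call $N$ \emph{infinitesimally projectively rigid} if $H^1(\pi_1N;\mathfrak{sl}_4(\R))=0$, where $\pi_1N$ acts through its holonomy in $\mathrm{SO}(3,1)$. In that case $N_{hyp}$ is isolated \cite{Weil}.

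Rigidity appears to be the common behavior. Cooper, Long, and Thistlethwaite \cite{CLT06} examined 4500 census manifolds and found that at most 61 of them deform. Heusener and Porti \cite{HP} proved that a cusped manifold which is infinitesimally projectively rigid relative to its cusps has infinitely many rigid Dehn fillings. Daly \cite{Daly} certified the rigidity of about two thousand surgeries on the figure-eight knot. For deformations into $\mathrm{SO}(4,1)$, surgeries on two-bridge knots were studied by Kapovich \cite{Kapovich} and by Francaviglia and Porti \cite{FP}.

Each of these results concerns the manifold $N$ itself, and rigidity is not inherited by finite covers. For example, an immersed closed totally geodesic surface lifts to an embedded one in some finite cover \cite{Long}, and that cover can be bent \cite{JM}. It is natural to ask how often a finite cover can be deformed (compare \cite{CLT07}). For the Dehn fillings $M(s)$ of a fixed cusped manifold $M$ this gives two questions. Can infinitely many $M(s)$ have a deformable finite cover? Can infinitely many of them contain an immersed closed totally geodesic surface?

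We answer both questions for a class of manifolds that includes all hyperbolic two-bridge knot complements. Let $M$ be an orientable finite volume hyperbolic 3-manifold with one cusp. Its \emph{canonical curve} is the component of the $\SL_2(\C)$ character variety through a lift of the holonomy. We say that $M$ has \emph{unitary type} if this curve contains infinitely many characters of representations into $\SU(2)$. The choice of lift does not matter. This condition on the canonical curve was considered by Chinburg, Reid, and Stover \cite{CRS}.

\begin{theorem}\label{t:main}
Let $M$ be the complement of a hyperbolic two-bridge knot, or more generally any one-cusped hyperbolic 3-manifold of unitary type. For all but finitely many slopes $s$, every finite cover of $M(s)$ is infinitesimally projectively rigid.
\end{theorem}

\begin{remark}
The finite set of excluded slopes does not depend on the cover, and no rigidity is assumed of $M$. Our proof does not determine this set, and it does not treat deformations into $\mathrm{SO}(4,1)$.
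\end{remark}

The theorem has the following geometric consequence.

\begin{corollary}\label{c:main}
Let $M$ be as in Theorem \ref{t:main}. For all but finitely many slopes $s$,
\begin{enumerate}
\item $N_{hyp}$ is an isolated point of $\gold{N}$ for every finite cover $N$ of $M(s)$, and
\item $M(s)$ contains no immersed closed totally geodesic surface.
\end{enumerate}
\end{corollary}

The figure-eight knot shows that these properties are created by the filling. Its complement is arithmetic and contains infinitely many totally geodesic surfaces. It also has finite volume properly convex deformations \cite{Ballas}, and its orbifold fillings of large order along the meridian deform \cite{HP}. Non-arithmetic manifolds are known to contain only finitely many totally geodesic surfaces \cite{BFMS}. Earlier proofs that a given manifold contains none rely on knowledge of its trace field, as in the work of Calegari \cite{Calegari}. We need no such knowledge.

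One step of our proof resembles an argument of Ballas \cite[Sections 3 and 4]{Ballas}. He places the holonomy of a deformed cusp in a continuous family of abelian groups that converges to the parabolic group. In the limit, a condition on the deformation along one peripheral curve becomes a condition on the cusp shape. We take a similar limit of cocycles with coefficients in an arbitrary unitary representation. If such cocycles extended over Dehn fillings arbitrarily near the complete structure, then the cusp shape would be real, which is impossible. Since the unitary representation is arbitrary, the obstruction applies to all finite covers at once. For representations with finite image this is closely related to the local rigidity theorem of Hodgson and Kerckhoff \cite{HK}.

The module relevant to projective deformations is not of the form covered by this obstruction. It is a tensor product of the adjoint holonomy with its complex conjugate. We show that a single Galois automorphism keeps the first factor near the complete structure and makes the second factor unitary. Testing cohomology on Galois conjugates of the coefficients is a standard device for arithmetic groups \cite{Clozel}, and real places are used against totally geodesic surfaces in \cite{Calegari}. Heights and unlikely intersections were applied to Dehn filling by Jeon \cite{Jeon} and by Agol and Jeon \cite{AJ}. Equidistribution for heights with real coefficients appears in work of DeMarco and Mavraki \cite{DM}.

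The paper is organized as follows. Section \ref{s:background} fixes notation and states the results we use from number theory. Section \ref{s:Z2} studies cocycles of the peripheral subgroup, and Section \ref{s:obstruction} proves the cusp shape obstruction. Section \ref{s:galois} finds the Galois automorphism. In Section \ref{s:twobridge} we show that two-bridge knots have unitary type and prove Theorem \ref{t:main}.

\section{Background}\label{s:background}

\subsection{Projective Rigidity}

Fix an integer $r\geq1$ and let $E=\Sym^{2r}\C^2$. This is an irreducible holomorphic representation of $\mathrm{PSL}_2(\C)$. Let $V_r=E\otimes\overline{E}$, where $\overline E$ is the complex conjugate representation. As a module over $\mathrm{PSL}_2(\C)\cong\mathrm{SO}_0(3,1)$,
\[
\mathfrak{sl}_4(\R)\otimes\C\cong\big(\mathfrak{so}(3,1)\otimes\C\big)\oplus V_1 .
\]
For a closed hyperbolic 3-manifold $N$ the first summand has no first cohomology, by Calabi--Weil rigidity. Hence $N$ is infinitesimally projectively rigid if and only if $H^1(\pi_1N;V_1)=0$ (see \cite[Section 3]{HP}). We will work with every $r$, since this costs nothing extra.

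A cocycle of a group $G$ is a map $\alpha$ into a $G$-module with $\alpha(\gamma\gamma')=\alpha(\gamma)+\gamma\alpha(\gamma')$. The coboundary of a vector $w$ is $dw(\gamma)=\gamma w-w$.

\subsection{The Curve of Dehn Fillings}

From now on $M$ is an orientable finite volume hyperbolic 3-manifold with one cusp. Let $\Gamma=\pi_1M$ and let $\Delta=\langle\mu,\lambda\rangle\cong\Z^2$ be a peripheral subgroup. We represent each slope by one primitive vector $s=(p,q)$, which we identify with $\mu^p\lambda^q$. We write $\Gamma_s=\Gamma/\langle\!\langle s\rangle\!\rangle=\pi_1M(s)$.

We use Thurston's Dehn filling theorem in the following form (see \cite{NZ} and \cite[Appendix B]{BP}). There are a number field $k\subset\C$, a smooth geometrically irreducible affine curve $C$ over $k$, a point $o\in C(k)$, and a homomorphism $\rho:\Gamma\to\SL_2(k[C])$ with the properties below. Here $\rho_c$ is the specialization of $\rho$ at $c\in C(\C)$.

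\begin{itemize}
\item[(C1)] Each $\rho_c$ is irreducible, $\rho_o$ lifts the holonomy of $M$, and the characters of the $\rho_c$ form a cofinite subset of the canonical curve.
\item[(C2)] The group $\rho(\Delta)$ is upper triangular, with
\[
\rho(\mu)=\begin{pmatrix}m&1\\0&m^{-1}\end{pmatrix}\quad\text{and}\quad\rho(\lambda)=\begin{pmatrix}l&*\\0&l^{-1}\end{pmatrix}.
\]
Near $o$ we have $m=\pm e^{u/2}$ and $l=\pm e^{v/2}$, where $u$ is a local coordinate centered at $o$. As $u\to0$ the ratio $v/u$ tends to the \emph{cusp shape} $\tau$, and $\tau\notin\R$.
\item[(C3)] For all but finitely many slopes $s=(p,q)$ there is a point $c_s$ near $o$ at which $pu+qv=2\pi i$. We have $\rho_{c_s}(s)=\pm I$, and $\rho_{c_s}$ induces the holonomy of the hyperbolic manifold $M(s)$. As $\abs{s}\to\infty$, $c_s\to o$.
\end{itemize}

To obtain $C$ from the canonical curve, choose $\gamma_0\in\Gamma$ loxodromic, adjoin eigenvalues of $\mu$ and $\gamma_0$, and normalize. Then put $\rho(\mu)$ in the form above, make $\rho(\gamma_0)$ lower triangular, and delete finitely many points. We only consider slopes for which $c_s$ is defined. The point $c_s$ is a zero of the non-constant function $m^{2p}l^{2q}-1$, so it is algebraic.

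Define a homomorphism $z:\Delta\to\C$ by $\rho_o(\gamma)=\pm\left(\begin{smallmatrix}1&z(\gamma)\\0&1\end{smallmatrix}\right)$. Then $z(\lambda)/z(\mu)=\tau$. Fix a neighborhood $\mathcal N_0$ of $o$ so small that on $\mathcal N_0\setminus\{o\}$ we have $m^2\neq1$ and $v/u\notin\R$. In particular,
\begin{equation}\label{e:nonunitary}
(\re u,\re v)\neq(0,0)\quad\text{on }\mathcal N_0\setminus\{o\}.
\end{equation}

Enlarge $k$ so that it contains $i$ and is stable under complex conjugation. Conjugating all coefficients gives a curve $C'$ over $k$, a homomorphism $\rho'$, and functions $m',l'$. There is an antiholomorphic bijection $c\mapsto\bar c$ from $C(\C)$ to $C'(\C)$, and $\rho'_{\bar c}=\overline{\rho_c}$. Let $E_c$ and $E'_{c'}$ denote $E$ with $\Gamma$ acting through $\rho_c$ and $\rho'_{c'}$, respectively. The $\Gamma_s$-module $V_r$ is then $E_{c_s}\otimes E'_{\bar c_s}$. It is determined by the algebraic point
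\[
P_s=(c_s,\bar c_s)\quad\text{of the surface}\quad S=C\times C'.
\]

\subsection{Heights and Small Points}

Let $h$ be the absolute logarithmic Weil height on $\Qbar$. We need two results from number theory.

\begin{theorem}[Bombieri--Masser--Zannier {\cite[Theorems 1 and 2]{BMZ}}]\label{t:bmz}
Let $Y\subset\Gm^n$, $n\geq2$, be an irreducible curve over $\Qbar$ that is not contained in a translate of a proper subtorus.
\begin{enumerate}
\item The points of $Y(\Qbar)$ that lie in a proper algebraic subgroup have bounded height.
\item Only finitely many points of $Y$ lie in an algebraic subgroup of codimension at least two.
\end{enumerate}
\end{theorem}

The second result uses adelic divisors on quasi-projective varieties, in the sense of Yuan and Zhang \cite{YZ}. These are limits, in the boundary topology, of $\Q$-divisors with Green functions on projective integral models. A limit of nef divisors is nef, and its intersection numbers, heights and curvature measures are the corresponding limits. A sequence of points is \emph{generic} if every proper Zariski closed subset contains only finitely many of its terms. The following is the height zero case of \cite[Theorem 5.4.3]{YZ}.

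\begin{theorem}[Yuan--Zhang]\label{t:yz}
Let $\overline D$ be a nef adelic divisor on a quasi-projective variety $Z$ of dimension $n$ over $k$. Suppose that its geometric degree $D^n$ is positive and that $\overline D^{\,n+1}=0$. Let $Q_j\in Z(\Qbar)$ be a generic sequence with $h_{\overline D}(Q_j)\to0$. Then the uniform probability measures on the orbits $\Gal(\Qbar/k)\cdot Q_j\subset Z(\C)$ converge, on compactly supported continuous functions, to $c_1(\overline D)^n/D^n$.
\end{theorem}

\section{Cusps and Cocycles of $\Z^2$}\label{s:Z2}

In this section we describe the restriction to $\Delta$ of a class that extends over a Dehn filling. The description is chosen so that it survives when $c$ tends to $o$.

Let $x_1,x_2$ be the standard basis of $\C^2$. The vectors $x_1$ and $x_1+(m^{-1}-m)x_2$ are eigenvectors of $\rho(\mu)$ with eigenvalues $m$ and $m^{-1}$. For $c\in\mathcal N_0$ set
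\[
e_c=x_1^{\,r}\big(x_1+(m(c)^{-1}-m(c))x_2\big)^r\in E.
\]
This vector is non-zero, is fixed by $\rho_c(\Delta)$, and depends continuously on $c$. At the complete structure $e_o=x_1^{2r}$.

Let $U$ be a unitary representation of $\Delta$ on a Hilbert space. For a cocycle $\beta:\Delta\to U$ define
\[
\Theta(\beta)=\langle\beta(\mu),\mu\beta(\lambda)\rangle-\langle\beta(\lambda),\lambda\beta(\mu)\rangle .
\]
This is the cup product of $\beta$ with itself, formed with the Hermitian pairing and evaluated on the fundamental class of the torus. Hence it depends only on the cohomology class of $\beta$. If $w\in U$ is $\Delta$-invariant and $\phi:\Delta\to\C$ is a homomorphism, then
\begin{equation}\label{e:theta}
\Theta(\phi\otimes w)=2i\,\im\big(\phi(\mu)\overline{\phi(\lambda)}\big)\Abs{w}^2 .
\end{equation}

\begin{lemma}\label{l:normalform}
Let $c\in\mathcal N_0\setminus\{o\}$, let $s$ be a slope with $\rho_c(s)=\pm I$, and let $U$ be a finite dimensional unitary representation of $\Gamma_s$. The pullback to $\Gamma$ of any class in $H^1(\Gamma_s;E_c\otimes U)$ is represented by a cocycle $\alpha$ such that $\alpha|_\Delta=e_c\otimes\beta$ and $\Theta(\beta)=0$.
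\end{lemma}

\begin{proof}
As a $\Delta$-module, $E_c$ is the sum of the characters $\zeta^j$ for $-r\leq j\leq r$, where $\zeta(\mu)=e^u$ and $\zeta(\lambda)=e^v$. The summand with $j=0$ is spanned by $e_c$. By \eqref{e:nonunitary}, $\zeta^j$ is not unitary for $j\neq0$. Thus $\zeta^j\otimes U$ is a sum of non-trivial characters of $\Delta$, and has no first cohomology. After subtracting a coboundary we may therefore assume that $\alpha|_\Delta=e_c\otimes\beta$ for a cocycle $\beta:\Delta\to U$.

The element $s$ acts trivially on $E_c$ and on $U$, so coboundaries vanish on $s$. Since our class comes from $\Gamma_s$, it follows that $\beta(s)=0$. Decomposing $U$ into characters shows that $\beta$ is cohomologous to a homomorphism $\Delta\to U^\Delta$, which also vanishes on $s$. This homomorphism factors through $\Delta/\langle s\rangle\cong\Z$, so it equals $\phi\otimes w$ with $\phi$ integer valued. Now \eqref{e:theta} gives $\Theta(\beta)=0$.
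\end{proof}

The cusp shape enters in the next lemma.

\begin{lemma}\label{l:parabolic}
Let $U$ be a unitary representation of $\Delta$ on a Hilbert space, and let $w\in E_o\otimes U$. Suppose that $dw=e_o\otimes\beta$ on $\Delta$ and that $\Theta(\beta)=0$. Then $w\in e_o\otimes U$.
\end{lemma}

\begin{proof}
Write $w=\sum_j x_1^{2r-j}x_2^{\,j}\otimes w_j$. Suppose for contradiction that the largest index $J$ with $w_J\neq0$ satisfies $J\geq1$. Up to a common sign, $\gamma\in\Delta$ fixes $x_1$ and sends $x_2$ to $x_2+z(\gamma)x_1$. The coefficient of index $J$ in $dw(\gamma)$ is $\gamma w_J-w_J$. It vanishes, so $w_J$ is $\Delta$-invariant. The coefficient of index $J-1$ is then
\begin{equation}\label{e:coefficient}
\gamma w_{J-1}-w_{J-1}+Jz(\gamma)w_J .
\end{equation}
If $J\geq2$ this also vanishes. Taking the inner product with $w_J$ gives $Jz(\gamma)\Abs{w_J}^2=0$ for all $\gamma\in\Delta$, which is false.

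If $J=1$ then \eqref{e:coefficient} equals $\beta(\gamma)$, so $\beta$ is cohomologous to $z\otimes w_1$. By \eqref{e:theta}, the equation $\Theta(\beta)=0$ says that $\tau=z(\lambda)/z(\mu)$ is real. This contradicts (C2).
\end{proof}

\section{An Obstruction From the Cusp Shape}\label{s:obstruction}

We now pass from the cusp to all of $M$. In the first two lemmas $U$ is a unitary representation of $\Gamma$ on a Hilbert space, possibly of infinite dimension. Fix a finite generating set $\Sigma$ of $\Gamma$ that contains $\mu$, $\lambda$, and two loxodromic elements $\gamma_1,\gamma_2$ with distinct axes. Fix an $\SU(2)$-invariant inner product on $E$. For cocycles with values in $E\otimes U$ we use the inner product with $\Abs{\alpha}^2=\sum_{\gamma\in\Sigma}\Abs{\alpha(\gamma)}^2$.

\begin{lemma}\label{l:gap}
There is a constant $K$ such that $\Abs{w}\leq K\Abs{dw}$ for all $w\in E_o\otimes U$.
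\end{lemma}

\begin{proof}
The element $\gamma_i$ acts diagonalizably on $E_o$. It fixes a line $L_i$, and its other eigenvalues have modulus different from $1$. If $\abs{\zeta}\neq1$ then the operator $\zeta U(\gamma_i)-1$ is bounded below by $\big|\abs{\zeta}-1\big|$. So the distance from $w$ to $L_i\otimes U$ is at most a constant times $\Abs{\gamma_iw-w}$. The axes are distinct, so $L_1\neq L_2$, and the lemma follows.
\end{proof}

The next lemma is a version of the vanishing theorems of Raghunathan \cite{Raghunathan} and of Menal-Ferrer and Porti \cite{MFP}. We include the argument because of the unitary twist.

\begin{lemma}\label{l:vanishing}
Let $\alpha:\Gamma\to E_o\otimes U$ be a cocycle with $\alpha(\Delta)\subset e_o\otimes U$. Then $\alpha$ is a coboundary.
\end{lemma}

\begin{proof}
Give the flat bundle over $M$ with fiber $E_o$ its usual metric. If $p_0\in\HH^3$ is the point fixed by $\SU(2)$, the norm of $e\in E$ at $gp_0$ is $\Abs{g^{-1}e}$. Tensor this with the flat metric of $U$. There is a constant $\kappa>0$ such that
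\begin{equation}\label{e:weitzenbock}
\kappa\Abs{\psi}_{L^2}^2\leq\Abs{d\psi}_{L^2}^2+\Abs{d^*\psi}_{L^2}^2
\end{equation}
for every smooth compactly supported 1-form $\psi$ with values in this bundle. For trivial $U$ this is proved in \cite{Raghunathan,MFP}. The Matsushima--Murakami formula writes the Laplacian as the Laplacian of a metric connection plus a pointwise operator, and that operator is positive definite for $E$. Both statements are local, so they remain true after tensoring with a flat unitary bundle.

We first represent $\alpha$ by a closed $L^2$ form. Use upper half space coordinates $(y,t)\in\C\times(0,\infty)$, in which $\gamma\in\Delta$ translates $y$ by $z(\gamma)$. Write $\alpha|_\Delta=e_o\otimes\beta$, and choose a smooth map $f_0:\C\to U$ with $f_0(y+z(\gamma))=\gamma f_0(y)+\beta(\gamma)$. Its derivative is bounded, since $\C/z(\Delta)$ is compact. Using a partition of unity on $M$, choose a smooth map $f:\HH^3\to E\otimes U$ such that
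\[
f(\gamma p)=\gamma f(p)+\alpha(\gamma)\quad\text{for all }\gamma\in\Gamma,
\]
and such that $f(y,t)=e_o\otimes f_0(y)$ for large $t$. The closed form $\omega=df$ descends to $M$. At height $t$ the norm of $e_o$ is a constant times $t^{-r}$, the norm of $df_0$ is $O(t)$, and the volume form is $t^{-3}$ times the Euclidean one. Since $\int_1^\infty t^{-2r-1}\,dt<\infty$, the form $\omega$ is in $L^2$.

Let $\omega_0$ be the component of $\omega$ orthogonal to the differentials of compactly supported smooth sections. It is weakly closed and weakly coclosed. It is therefore smooth, as one sees by applying interior elliptic estimates to its coordinates in a local flat orthonormal frame of $U$. Since $M$ is complete, there are compactly supported cutoff functions $\chi_j$ increasing to $1$ with $\abs{d\chi_j}\leq1/j$. Applying \eqref{e:weitzenbock} to $\chi_j\omega_0$ gives
\[
\kappa\Abs{\chi_j\omega_0}_{L^2}^2\leq2j^{-2}\Abs{\omega_0}_{L^2}^2 .
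\]
Hence $\omega_0=0$, and $\omega$ is the $L^2$ limit of $df_j$ for some compactly supported sections $f_j$.

Lift $f_j$ to $\HH^3$ and put $F_j=f-f_j$. Then $F_j(\gamma p)=\gamma F_j(p)+\alpha(\gamma)$, and $dF_j\to0$ locally in $L^2$. Let $B_0$ be a ball, and let $B$ be a larger ball containing $B_0$ and its translates by $\Sigma$. By the Poincar\'e inequality there are vectors $w_j$ with $F_j+w_j\to0$ in $L^2(B)$. For $\gamma\in\Sigma$ and $p\in B_0$,
\[
\alpha(\gamma)-dw_j(\gamma)=\big(F_j(\gamma p)+w_j\big)-\gamma\big(F_j(p)+w_j\big).
\]
Integrating over $B_0$ shows that $dw_j\to\alpha$. By Lemma \ref{l:gap} the $w_j$ converge to some $w$, and $\alpha=dw$.
\end{proof}

We can now prove the obstruction. Note that $\rho_c$ below need not induce the holonomy of $M(s)$. The value of $pu+qv$ at $c$ may be a large multiple of $2\pi i$.

\begin{proposition}\label{p:obstruction}
There is a neighborhood $\mathcal N\subset\mathcal N_0$ of $o$, depending only on $M$ and $r$, with the following property. If $c\in\mathcal N$ and $s$ is a slope with $\rho_c(s)=\pm I$, then
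\[
H^1(\Gamma_s;E_c\otimes U)=0
\]
for every finite dimensional unitary representation $U$ of $\Gamma_s$.
\end{proposition}

\begin{proof}
Suppose not. Then there are points $c_n\to o$, slopes $s_n$, and unitary representations $U_n$ for which this group is non-zero. We have $c_n\neq o$ because $\rho_o$ is faithful modulo $\pm I$. Pulling back from $\Gamma_{s_n}$ to $\Gamma$ is injective on $H^1$. So Lemma \ref{l:normalform} gives cocycles $\alpha_n:\Gamma\to E_{c_n}\otimes U_n$ that are not coboundaries and satisfy
\begin{equation}\label{e:sequence}
\alpha_n|_\Delta=e_{c_n}\otimes\beta_n,\qquad\Theta(\beta_n)=0 .
\end{equation}
Adding $d(e_{c_n}\otimes w)$ to $\alpha_n$, for $w\in U_n$, changes $\beta_n$ by a coboundary and so preserves \eqref{e:sequence}. We may therefore assume that $\alpha_n$ is orthogonal to $d(e_{c_n}\otimes U_n)$. It is still non-zero, and we scale it so that $\Abs{\alpha_n}=1$.

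Let $U$ be the Hilbert space ultraproduct of the $U_n$ along a non-principal ultrafilter. This is a unitary representation of $\Gamma$. Since $E$ is finite dimensional, the ultraproduct of the spaces $E\otimes U_n$ is $E\otimes U$. Since $\rho_{c_n}\to\rho_o$, the sequence $\alpha_n(\gamma)$ is bounded for each $\gamma\in\Gamma$, and these sequences define a cocycle $\alpha:\Gamma\to E_o\otimes U$. Since $e_{c_n}\to e_o\neq0$, the $\beta_n$ likewise define a cocycle $\beta:\Delta\to U$.

The norm, the inner product and $\Theta$ are each given by finitely many inner products of values of cocycles, so they pass to the limit. We obtain
\[
\Abs{\alpha}=1,\qquad\alpha|_\Delta=e_o\otimes\beta,\qquad\Theta(\beta)=0,\qquad\alpha\perp d(e_o\otimes U).
\]
By Lemma \ref{l:vanishing}, $\alpha=dw$ for some $w$. By Lemma \ref{l:parabolic}, $w\in e_o\otimes U$. Thus $\alpha$ is orthogonal to itself, which contradicts $\Abs{\alpha}=1$.
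\end{proof}

\section{Galois Conjugates of Dehn Fillings}\label{s:galois}

In this section we show that the Galois conjugates of $c_s$ and $\bar c_s$ move independently of each other when $s$ is long. We begin with a height bound, which is known (see \cite{Jeon}).

\begin{lemma}\label{l:height}
The heights of $m(c_s)$, $l(c_s)$, $m'(\bar c_s)$ and $l'(\bar c_s)$ are bounded independently of $s$.
\end{lemma}

\begin{proof}
If a monomial $m^al^b$ is constant on $C$, then $au+bv=0$ near $o$. Hence $a+b\tau=0$ and $a=b=0$. So Theorem \ref{t:bmz}(1) applies to the closure of the image of $(m,l):C\to\Gm^2$. The point $c_s$ satisfies $m^{2p}l^{2q}=1$, which bounds the first two heights. Complex conjugation preserves heights, which bounds the other two.
\end{proof}

\begin{lemma}\label{l:generic}
A proper Zariski closed subset of $S$ contains $P_s$ for only finitely many slopes $s$.
\end{lemma}

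\begin{proof}
Let $\mathbf w_s=(u(c_s),v(c_s))\in\C^2$. These vectors are non-zero and tend to $0$. In particular each point of $S$ equals $P_s$ for only finitely many $s$. If the lemma fails, there is thus a closed irreducible curve $Y\subset S$ that contains $P_s$ for all $s$ in an infinite set $\mathcal S$. The curve $Y$ is defined over $\Qbar$, and it contains the limit point $(o,\bar o)$.

Consider the map $F=(m^2,l^2,m'^2,l'^2):Y\to\Gm^4$, and note that $F(o,\bar o)$ is the identity. For $(\mathbf a,\mathbf b)\in\Z^2\oplus\Z^2$, the corresponding monomial in the coordinates of $F$ has the value
\[
\exp(\mathbf a\cdot\mathbf w_s+\mathbf b\cdot\overline{\mathbf w}_s)
\]
at $P_s$. It follows that $F$ is non-constant, and that $F(P_s)$ takes each value only finitely often.

Let $\Lambda\subset\Z^2\oplus\Z^2$ be the group of exponents of the monomials that are constant on $Y$. Each such constant is $1$. Since $Y$ is irreducible, $\Lambda$ is saturated, so it defines a subtorus $H\subset\Gm^4$. The curve $F(Y)$ lies in $H$ and in no translate of a proper subtorus of $H$. Since $\Lambda$ is finitely generated and $\mathbf w_s\to0$, after discarding finitely many slopes from $\mathcal S$ we have
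\begin{equation}\label{e:relations}
\mathbf a\cdot\mathbf w_s+\mathbf b\cdot\overline{\mathbf w}_s=0\qquad\text{for all }(\mathbf a,\mathbf b)\in\Lambda\text{ and }s\in\mathcal S .
\end{equation}

By (C3), $s\cdot\mathbf w_s=2\pi i$. So the monomials with exponents $(s,0)$ and $(0,s)$ equal $1$ at $P_s$. If these exponents are linearly independent modulo $\Lambda$, then $F(P_s)$ lies in a subgroup of codimension two in $H$. By Theorem \ref{t:bmz}(2) this happens for only finitely many $s$, which we also discard. For each remaining $s$ there are integers $A,B$, not both zero, with $(As,Bs)\in\Lambda$. Equation \eqref{e:relations} gives $2\pi i(A-B)=0$. Hence $A=B$, and $(s,s)\in\Lambda$.

Now take two distinct remaining slopes $s$ and $s'$, with $c_s\in\mathcal N_0$. Applying \eqref{e:relations} at $s$ to $(s,s)$ and $(s',s')$ gives $s\cdot\re\mathbf w_s=s'\cdot\re\mathbf w_s=0$. Distinct slopes are linearly independent, so $\re\mathbf w_s=0$. This contradicts \eqref{e:nonunitary}.
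\end{proof}

\begin{remark}
Lemma \ref{l:generic} uses the fact that the vectors $s$ are pairwise non-proportional. It fails for the orbifold fillings $(n,0)$, all of which satisfy $mm'=1$. This is consistent with the deformable orbifolds of \cite{HP}.
\end{remark}

For $\xi=(\xi_1,\xi_2)\in\R^2$ define harmonic functions on $C(\C)$ and $C'(\C)$ by
\[
H_\xi=\xi_1\log\abs{m}+\xi_2\log\abs{l},\qquad H'_\xi=\xi_1\log\abs{m'}+\xi_2\log\abs{l'} .
\]
Near $o$ we have $H_\xi=\frac12\re(\xi_1u+\xi_2v)$. If $\xi\neq0$ then $\xi_1+\xi_2\tau\neq0$, so both functions are non-constant.

\begin{lemma}\label{l:equidistribution}
Let $s_n$ be distinct slopes with $s_n/\abs{s_n}\to\xi$. Let $\mathcal O\subset C(\C)$ and $\mathcal O'\subset C'(\C)$ be open sets that contain a zero of $H_\xi$ and of $H'_\xi$, respectively. For all large $n$ there is $\sigma\in\Gal(\Qbar/k)$ with $\sigma P_{s_n}\in\mathcal O\times\mathcal O'$.
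\end{lemma}

\begin{proof}
We construct an adelic divisor to which Theorem \ref{t:yz} applies. For $\eta\in\R^2$ and a place $\nu$ of $k$, put
\[
g_{\eta,\nu}=\big|\eta_1\log\abs{m}_\nu+\eta_2\log\abs{l}_\nu\big|+\big|\eta_1\log\abs{m'}_\nu+\eta_2\log\abs{l'}_\nu\big| .
\]
Fix a quasi-projective integral model of $S$ on which $m,l,m',l'$ are units. For non-zero $\eta\in\Z^2$ consider the map
\[
(m^{\eta_1}l^{\eta_2},\,m'^{\eta_1}l'^{\eta_2}):S\to\Gm^2\subset\mathbb P^1\times\mathbb P^1 .
\]
The toric boundary of $\mathbb P^1\times\mathbb P^1$, with its canonical Green functions, is nef and has arithmetic self-intersection zero. Its pullback is a nef divisor $\overline D_\eta$ on a projective model of $S$, supported on the boundary, with Green functions $g_{\eta,\nu}$. By the projection formula $\overline D_\eta^{\,3}=0$. We extend the definition to $\eta\in\Q^2$ by homogeneity. At every place,
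\begin{equation}\label{e:lipschitz}
\abs{g_{\eta,\nu}-g_{\eta',\nu}}\leq\abs{\eta-\eta'}\,\big(g_{(1,0),\nu}+g_{(0,1),\nu}\big).
\end{equation}
So as a rational $\eta$ tends to $\xi$, the divisors $\overline D_\eta$ are Cauchy in the boundary topology. Their limit $\overline D_\xi$ is nef, has Green functions $g_{\xi,\nu}$, and satisfies $\overline D_\xi^{\,3}=0$.

The geometric degree of $\overline D_\xi$ is $2\delta^2$, where
\[
\delta=\sum_x\abs{\xi_1\ord_xm+\xi_2\ord_xl}
\]
and $x$ runs over the smooth projective model of $C$. This is clear for integral $\xi$, and follows in general by homogeneity and continuity. If $\delta$ were zero, $H_\xi$ would extend to a harmonic function on a compact Riemann surface and would be constant. Hence the degree is positive.

The height $h_\eta(P)$ associated with $\overline D_\eta$ is the weighted sum over all places of the values of $g_\eta$ at $P$. At $P_s$ the monomials $m^pl^q$ and $m'^pl'^q$ equal $\pm1$, so $h_{s/\abs{s}}(P_s)=0$. By \eqref{e:lipschitz} and Lemma \ref{l:height}, there is a constant $K$ with
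\[
0\leq h_\xi(P_{s_n})\leq K\big|\xi-s_n/\abs{s_n}\big|\longrightarrow0 .
\]
The sequence $P_{s_n}$ is generic by Lemma \ref{l:generic}.

Theorem \ref{t:yz} now applies. The Green function of $\overline D_\xi$ on $S(\C)$ is $\abs{H_\xi}+\abs{H'_\xi}$. So the limit of the Galois orbits is a positive multiple of the product of the positive measures $dd^c\abs{H_\xi}$ and $dd^c\abs{H'_\xi}$. By the minimum principle, the absolute value of a non-constant harmonic function is not harmonic near any of its zeros. The limit measure therefore gives positive mass to $\mathcal O\times\mathcal O'$, and the lemma follows.
\end{proof}

We now come to the main result of this section. This is the only place where unitary type is needed.

\begin{proposition}\label{p:galois}
Suppose that $M$ has unitary type, and let $\mathcal N$ be an open neighborhood of $o$. For all but finitely many slopes $s$ there is $\sigma\in\Gal(\Qbar/k)$ such that $\sigma c_s\in\mathcal N$ and $\rho'_{\sigma\bar c_s}$ is conjugate into $\SU(2)$.
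\end{proposition}

\begin{proof}
If not, there are distinct slopes $s_n$ for which the conclusion fails. We may assume that $s_n/\abs{s_n}$ converges to some $\xi$.

The set of $c'\in C'(\C)$ for which $\rho'_{c'}$ has the character of an $\SU(2)$ representation is semi-algebraic. It is infinite by hypothesis and (C1), so it contains a smooth embedded arc $I$. The representations on $I$ are irreducible, and hence conjugate into $\SU(2)$. In particular $\abs{m'}=\abs{l'}=1$ on $I$, so every $H'_\eta$ vanishes on $I$.

The critical points of $H'_\xi$ are isolated, so we can choose an interior point of $I$ that is not one of them. Around this point choose a box $\mathcal O'$ with real coordinates $(a,b)$, such that $\{b=0\}\subset I$ and $\partial H'_\xi/\partial b\neq0$ on the closure of the box. For all $\eta$ near $\xi$ we still have $\partial H'_\eta/\partial b\neq0$. For these $\eta$ the zero set of $H'_\eta$ in $\mathcal O'$ is exactly $\{b=0\}$.

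Since $H_\xi(o)=0$, Lemma \ref{l:equidistribution} gives, for large $n$, an automorphism $\sigma$ with $\sigma c_{s_n}\in\mathcal N$ and $\sigma\bar c_{s_n}\in\mathcal O'$. Write $s_n=(p,q)$. The equation $m'^{2p}l'^{2q}=1$ holds at $\bar c_{s_n}$, and so also at $\sigma\bar c_{s_n}$. Thus $\sigma\bar c_{s_n}$ is a zero of $H'_\eta$ for $\eta=s_n/\abs{s_n}$. For large $n$ it must lie on $I$, which contradicts the choice of $s_n$.
\end{proof}

\section{Two-bridge Examples}\label{s:twobridge}

In this section we check the hypothesis for two-bridge knots and then assemble the proof of Theorem \ref{t:main}. The next lemma is known to experts (compare \cite{CRS}). We give a short proof from Riley's description of the characters.

\begin{lemma}\label{l:twobridge}
The complement of a hyperbolic two-bridge knot has unitary type.
\end{lemma}

\begin{proof}
Let $n=2j+1$ be the determinant of the knot. The knot group is $\langle a,b\mid wa=bw\rangle$, where $a$ and $b$ are meridians and $w=a^{\pm1}b^{\pm1}\cdots a^{\pm1}b^{\pm1}$ has length $2j$. A character is determined by $x=\tr a=\tr b$ and $t=\tr ab^{-1}$. By Riley \cite{Riley}, the characters of the non-abelian representations form the zero set of a polynomial $\Phi(x,t)\in\Z[x,t]$ that is monic of degree $j$ in $t$. The canonical curve is the zero set of a factor of $\Phi$. This factor is monic of positive degree in $t$, so the curve contains a point $(0,t_0)$.

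We find all the roots of $\Phi(0,t)$. Send $a$ and $b$ to purely imaginary unit quaternions at an angle $\theta\in(0,\pi)$. Then $g=ab^{-1}$ has trace $2\cos\theta$, and $w=\pm g^j$. Since $bgb^{-1}=g^{-1}$, the relation $wa=bw$ is equivalent to $g^n=1$. Hence the $j$ distinct numbers $2\cos(2\pi i/n)$, for $i=1,\dots,j$, are roots of $\Phi(0,t)$. So $t_0$ is a simple root and lies in $(-2,2)$.

By the implicit function theorem, near $(0,t_0)$ the zero set of $\Phi$ is the graph of a holomorphic function $t(x)$ that is real for real $x$. This graph lies in the canonical curve. For small real $x$ we have $x^2-2<t(x)<2$. Every value in that range is $\tr ab^{-1}$ for some non-commuting $a,b\in\SU(2)$ of trace $x$. An irreducible pair of matrices is determined up to conjugacy by these three traces. Thus $(x,t(x))$ is an $\SU(2)$ character of the knot group for all small real $x$.
\end{proof}

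\begin{remark}
A hyperbolic knot in $S^3$ also has unitary type if all of its irreducible characters lie on the canonical curve. Indeed, by Kronheimer and Mrowka \cite{KM}, each $1/n!$ surgery has an irreducible $\SU(2)$ representation. A representation that factors through two of these surgeries sends the longitude to an element of finite order. If it factors through infinitely many, it kills the meridian and is trivial. So infinitely many distinct characters arise.

On the other hand, suppose that $M$ contains a closed totally geodesic surface whose character is constant along the canonical curve. That surface persists in all long fillings, and the conclusion of Theorem \ref{t:main} fails. Such a manifold is not of unitary type.
\end{remark}

Combining Sections \ref{s:obstruction} and \ref{s:galois} gives the following vanishing theorem.

\begin{theorem}\label{t:vanishing}
Let $M$ have unitary type and let $r\geq1$. For all but finitely many slopes $s$, we have $H^1(\Pi;V_r)=0$ for every finite index subgroup $\Pi$ of $\pi_1M(s)$.
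\end{theorem}

\begin{proof}
Let $\mathcal N$ be an open neighborhood as in Proposition \ref{p:obstruction}. Let $s$ be any slope for which Proposition \ref{p:galois} provides an automorphism $\sigma$, and put $c=\sigma c_s$ and $c'=\sigma\bar c_s$. Since $\rho$ and $\rho'$ are defined over $k$, the representations $\rho_c$ and $\rho'_{c'}$ are obtained from $\rho_{c_s}$ and $\rho'_{\bar c_s}$ by applying $\sigma$ to matrix entries. In particular both send $s$ to $\pm I$, so $E_c$ and $E'_{c'}$ are $\Gamma_s$-modules.

Let $\Pi\leq\Gamma_s$ have finite index. It is finitely presented, so the dimension of its first cohomology is determined by the ranks of two matrices with entries in $\Qbar$. These ranks are unchanged by $\sigma$. Hence
\[
\dim H^1(\Pi;V_r)=\dim H^1(\Pi;E_{c_s}\otimes E'_{\bar c_s})=\dim H^1(\Pi;E_c\otimes E'_{c'}).
\]
By Shapiro's lemma the last group is $H^1(\Gamma_s;E_c\otimes U)$, where
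\[
U=E'_{c'}\otimes\C[\Gamma_s/\Pi].
\]
The representation $\rho'_{c'}$ is conjugate into $\SU(2)$, and $\C[\Gamma_s/\Pi]$ is a permutation representation. So $U$ is a finite dimensional unitary representation of $\Gamma_s$. Since $c\in\mathcal N$, Proposition \ref{p:obstruction} shows that $H^1(\Gamma_s;E_c\otimes U)=0$.
\end{proof}

It remains to deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:twobridge} we may assume that $M$ has unitary type. Apply Theorem \ref{t:vanishing} with $r=1$. For all but finitely many $s$, every finite cover $N$ of $M(s)$ satisfies $H^1(\pi_1N;V_1)=0$. As noted in Section \ref{s:background}, this means that $N$ is infinitesimally projectively rigid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Let $s$ be a slope for which the conclusion of Theorem \ref{t:main} holds, and let $N$ be a finite cover of $M(s)$. By Weil \cite{Weil}, every representation of $\pi_1N$ into $\mathrm{PGL}_4(\R)$ near the holonomy is conjugate to it. Projective structures on a closed manifold are locally determined by their holonomy, which proves (1).

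Suppose that $M(s)$ contains an immersed closed totally geodesic surface. By Long \cite{Long}, some finite cover $N$ contains an embedded two-sided one. Bending along it gives a non-zero class in $H^1(\pi_1N;\mathfrak{sl}_4(\R))$, by Johnson and Millson \cite{JM}. This contradicts Theorem \ref{t:main} and proves (2).
\end{proof}

\end{document}
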